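# Geodesic nets of bounded length: a vertex bound in all dimensions, and generic finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stationary geodesic net of length at most $L$ in a closed Riemannian manifold has at most $L^{CL}$ vertices, and that the same bound holds locally. This solves Becker-Kahn's "bus stop problem" in every dimension. Combining the bound with Staffa's structure theorem, we prove that a generic metric has only finitely many stationary geodesic nets below each length.

## 1. Introduction

A *net* in a smooth Riemannian manifold is a closed subset that is locally a finite embedded graph with geodesic edges. Each edge has a positive integer multiplicity, and at every point the outgoing unit tangents, counted with multiplicity, sum to zero. A *vertex* is a point from which at least three edges issue. Length is counted with multiplicity. Nets are exactly the stationary integral 1-varifolds [AA].

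Becker-Kahn asked whether the length of a net in a closed manifold bounds its number of vertices [NP, §2]. The local form of this question is the *bus stop problem* [B, Conjecture 2]. A Euclidean form goes back to Gromov; see [NP, §3].

**Previous results.**

- Frolov et al. [FGKN] solved the problem for surfaces. As reported in [B], their bound for a planar net close to a line of multiplicity $k$ is $(50k)^{8k^2}$.
- Bosch [B] treated nets in flat $\mathbb R^n$ close to a line of multiplicity $k$, and indicates the bound $n^{3(k-1)/2}(5k)^{k^2}$. He leaves the problem open in dimensions $n\ge3$.
- Staffa [S], following White [W], proved that for a generic metric every connected net is *nondegenerate*: each null vector of the second variation is tangent to the edges. Such a metric has countably many nets. Finiteness does not follow, since nets can converge to a net of another combinatorial type.
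- On surfaces, Chodosh and Mantoulidis [CM] proved a related bumpy metrics theorem. In place of finiteness, they showed that generically the nets with bounded length and boundedly many vertices form a set of Lusternik–Schnirelmann category zero.

**New results.**

**Theorem A.**

1. *Let $U\Subset U'$ be open subsets of a Riemannian manifold $M$. There is $C=C(M,U,U')$ such that, for $L\ge2$, every net in $U'$ of length at most $L$ has at most $L^{CL}$ vertices in $U$.*
2. *Consider a finite embedded graph in $\mathbb R^N$ with straight edges and positive integer multiplicities. Suppose it is balanced except at $k$ points, where the norms of the tangent sums add up to $b$. Then it has at most $(k+b)^{C(k+b)}$ balanced vertices. Here $C$ is absolute, and in particular independent of $N$.*

Near a line of multiplicity $k\ge 2$ the proof gives $k^{Ck}$ in every dimension. This improves the order of growth of both bounds above.

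**Theorem B.** *Let $M$ be a closed manifold of dimension at least two, and let $L>0$. For a $C^\infty$-open and dense set of metrics, there are only finitely many nets of length less than $L$. On this set the connected ones are all nondegenerate, and their number is locally constant. In particular, a Baire-generic metric has finitely many nets below every length.*

**Corollary C.** *In a closed real-analytic Riemannian manifold, the lengths of nets form a closed discrete set. The densities of two-dimensional stationary integral varifolds, in Euclidean spaces of all dimensions taken together, also form a closed discrete set.*

**Method.** For Theorem A we regard nearly radial strands as colliding particles. Splitting into noninteracting clusters, and virial quantities, are classical tools for counting collisions [Si, I]. The decomposition into strands and the conservation of their total tangent also appear in [B].

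Theorem B uses the key idea of [S]: organize nets into a manifold over the space of metrics, perturb the metric while keeping a given net stationary, and apply Sard's theorem. We apply this idea to sequences of nets whose combinatorial type changes in the limit.

## 2. Monotonicity

Embed $M$ isometrically in $\mathbb R^N$ by Nash's theorem. In §§2–4, balls and distances are Euclidean, and $c,C$ and the constants in $O(\cdot)$ are absolute.

Unit speed geodesics satisfy $x''=A(x,x')$, where $A$ is the second fundamental form. Over the compact part of $M$ under consideration, there is $\kappa\ge0$ such that

$$|A(x,\tau)|\le\kappa,\qquad |A(x,\tau)-A(y,\sigma)|\le\kappa^2|x-y|+\kappa|\tau-\sigma| \tag{2.1}$$

for unit tangent vectors $\tau$ at $x$ and $\sigma$ at $y$. Dilation by $\lambda$ replaces $\kappa$ by $\kappa/\lambda$. We shall deduce Theorem A from the following statement.

**Proposition 2.1.** *Let $V$ be a net, relatively closed in $B_4$, of length at most $\Lambda$, where $\Lambda\ge2$. If $\kappa\le c\Lambda^{-9}$, then $V$ has at most $\Lambda^{C\Lambda}$ vertices in $B_1$.*

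In the rest of this section we assume only $\kappa\le1/10$. For a compact piece $D$ of $V$ and a vector field $v$ on $\mathbb R^N$, balancing gives

$$\int_D(\tau\cdot\partial_\tau v+A\cdot v)=\sum_{\text{ends of }D}v\cdot\tau_{\rm out}. \tag{2.2}$$

Fix $p\in V\cap B_1$, and put $r=|x-p|$ and $\omega=(x-p)/r$. The function $r^2$ is strictly convex along edges. Thus all but finitely many $r\in(0,2]$ are *regular*, meaning that the sphere of radius $r$ avoids the vertices and meets the edges transversally.

At a regular radius, list the $n(r)$ intersection points with multiplicity. Let $\tau_i$ be the outward unit tangents, put $c_i=\tau_i\cdot\omega_i$, and define

$$F=\sum c_i,\qquad G=\sum\frac{1-c_i^2}{c_i}\ \ge\ 2(n-F).$$

The length $\ell(r)$ of $V\cap B_r(p)$ satisfies $\ell'=F+G$. By (2.2),

$$rF(r)=\int_{V\cap B_r(p)}\bigl(1+A\cdot(x-p)\bigr).$$

Hence $F$ extends to a locally absolutely continuous function with $|F'-G/r|\le\kappa(F+G)$. In particular,

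$$F'\ge \frac G{2r}-\kappa F. \tag{2.3}$$

So $e^{\kappa r}F$ is nondecreasing. Since $F(0+)\ge2$ and $F(2)\le0.6\Lambda$, we obtain

$$1\le F(r)\le\Lambda,\qquad r\le\ell(r)\le2\Lambda r\qquad(0<r\le2). \tag{2.4}$$

Applying (2.4) at the points of a maximal $t/3$-separated subset gives the following.

**Covering property.** *If $0<t\le r\le2$, a subset of $V\cap B_1$ of diameter at most $r$ is a union of at most $C\Lambda r/t$ subsets of diameter less than $t$.*

## 3. Collisions of nearly radial strands

An *$(m,\varepsilon)$-bundle* with centre $p$ over $I=[a,b]\subset(0,2]$ consists of $m$ piecewise geodesic curves $x_i:I\to M$, called *strands*, with these properties:

- $|x_i(r)-p|=r$.
- The forward unit tangents satisfy $|\tau_i-\omega_i|\le\varepsilon$, where $\omega_i=(x_i-p)/r$.
- For $a<r<b$ and every point $y$,

$$\sum_{x_i(r)=y}\tau_i(r-)=\sum_{x_i(r)=y}\tau_i(r+). \tag{3.1}$$

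Strands may overlap. The *vertices* of the bundle are the points over $(a,b)$ near which the union of the strands is not a single geodesic arc.

**Proposition 3.1.** *There is $c_1>0$ such that, if $\varepsilon\le c_1m^{-4}$ and $\kappa\le\varepsilon^2$, an $(m,\varepsilon)$-bundle has at most $(Cm^2)^m$ vertices.*

Define

$$X=(x_i-x_j)_{i<j},\quad T=(\tau_i-\tau_j)_{i<j},\quad Y=X-rT,\quad Z=r|T|+|Y|.$$

Where $X\ne0$, call $\xi=X/|X|$ the *shape*. Although $T$ can jump, we have

$$|T|^2=m^2-\Bigl|\sum\tau_i\Bigr|^2,\qquad X\cdot T=m\sum x_i\cdot\tau_i-\Bigl(\sum x_i\Bigr)\cdot\Bigl(\sum\tau_i\Bigr).$$

By (3.1), these quantities do not jump. Therefore $|T|$ and $|X-(r-r_0)T|$ are continuous for every constant $r_0$. Being piecewise Lipschitz, they are Lipschitz.

Put $\eta(r)=\max_i|\tau_i-\omega_i|\le\varepsilon$ and $c_i=\tau_i\cdot\omega_i$. Between breaks,

$$x_i'=\tau_i/c_i,\qquad \tau_i'=A(x_i,\tau_i)/c_i.$$

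Since $c_i=1-\frac12|\tau_i-\omega_i|^2$, we have $|c_i-c_j|\le\eta|Y_{ij}|/r$. Subtracting the equations for $i$ and $j$, and using (2.1) and $|X|\le Z$, gives

$$|X'-T|\le C\eta Z/r,\qquad |T'|\le C\kappa Z/r. \tag{3.2}$$

**Lemma 3.2.** *Suppose $m\varepsilon\le c$, $\kappa\le\varepsilon^2$ and $X\not\equiv0$. Then $Z>0$, and there is a compact interval $I_0\subset I$, possibly empty, such that:*

1. *On $I\setminus I_0$ we have $|X|\ge Z/3$, and the path $\xi$ has total length at most $13$.*
2. *On $I_0$, each of $r$ and $Z$ varies by at most a factor $C$. Both $r|T|$ and $|Y|$ lie between $Z/5$ and $Z$.*

*Proof.* The function $E=\sum(1-c_i)$ is continuous by (3.1). Between breaks,

$$c_i'=\frac{1-c_i^2}{rc_i}+\frac{A\cdot\omega_i}{c_i},$$

so $E'\le-2E/r+2m\kappa$. Integration gives

$$\eta\le\sqrt{2E}\le C\sqrt m\,\varepsilon\,(a/r+\sqrt r).$$

By (3.2), the function $\mu=C(\eta/r+\kappa)$ therefore satisfies

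$$|X'-T|+r|T'|\le\mu Z,\qquad \int_I\mu\,dr\le\frac1{10}.$$

Write $u=r|T|$ and $y=|Y|$. Almost everywhere, $|u'-u/r|\le\mu Z$ and $|y'|\le\mu Z$. Thus $|Z'|\le(1/r+2\mu)Z$, and Gronwall's inequality shows that $Z$ never vanishes. The function $\alpha=u/Z\in[0,1]$ satisfies

$$\Bigl|\alpha'-\frac{\alpha(1-\alpha)}r\Bigr|\le\mu.$$

Consequently $\int_I\alpha(1-\alpha)\,dr/r\le2$, and $\alpha$ never decreases by more than $1/10$.

Let $I_0$ be the smallest interval containing $\{1/3\le\alpha\le2/3\}$. On $I_0$ we have $7/30\le\alpha\le23/30$. Hence $\int_{I_0}dr/r\le12$, and (2) follows.

Outside $I_0$ we have $|X|\ge|u-y|\ge Z/3$. Since $rT=X-Y$,

$$\operatorname{dist}(T,\mathbb RX)\le\min(u,y)/r\le2\alpha(1-\alpha)Z/r.$$

Therefore

$$|\xi'|=\operatorname{dist}(X',\mathbb RX)/|X|\le6\alpha(1-\alpha)/r+3\mu.$$

Integrating proves (1). ∎

*Proof of Proposition 3.1.* If $X\equiv0$, the bundle is a single geodesic. Assume otherwise.

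Call a compact subinterval *split* if the strands can be divided into two nonempty groups that do not meet over it. Each group is then a bundle over that subinterval.

An interval on which $\xi$ has oscillation at most $m^{-2}$ is split. Indeed, at any one radius, two of the points $x_i$ are more than $|X|/m$ apart. Project all the points to the line through these two, and divide at the largest gap. Then $|\xi_{ij}|>m^{-2}$ for pairs in different groups, so these components cannot vanish on the interval.

We claim that $I$ is covered by at most $Cm^2$ split intervals, together with at most one further interval over which there is at most one vertex. Lemma 3.2 gives such a cover of $I\setminus I_0$. It remains to treat $I_0$.

*Step 1: the closest approach.* Let $r_0$ minimize $|X|$ on $I_0$. Put $\sigma=|T(r_0)|>0$ and $h=|X(r_0)|/\sigma$. Throughout $I_0$, both $|T|$ and $Z/r$ are comparable to $\sigma$.

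By (3.2), the derivative of $X-(r-r_0)T$ between breaks is $O(\varepsilon\sigma)$. Its norm is continuous, so

$$|X-(r-r_0)T|\le|X(r_0)|+C\varepsilon\sigma|r-r_0|.$$

It follows that $c\sigma|r-r_0|\le|X(r)|+|X(r_0)|\le2|X(r)|$. Also $|X|\ge\sigma h$ and $|X'|\le C\sigma$. Hence

$$|\xi'|\le\frac C{h+|r-r_0|}\quad\text{on }I_0. \tag{3.3}$$

If $h>0$, the shape has bounded length on $I_0\cap\{|r-r_0|\le4h\}$. If $h=0$, replace $h$ by a positive number so small that $x_1(r_0)$ is the only possible vertex over this range. This range is then the further interval in the claim, and (3.3) remains valid outside it.

Consider the side $r=r_0+t$, where $0\le t\le t_1:=\max I_0-r_0$. By (3.3), it remains only to cover $4h\le t\le t_1/4$. Assume this range is nonempty.

*Step 2: moving the centre.* We have $|Y|\le Cm\varepsilon r$. Lemma 3.2(2) then gives $|T|+|X|/r\le Cm\varepsilon$ on $I_0$. Also $|\omega_i'|\le2\varepsilon/r$. Thus, with $e=\omega_1(r_0)$, all of $\omega_i$, $\tau_i$ and $x_i'$ equal $e+O(m\varepsilon)$ on $I_0$.

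Put $\tilde p=x_1(r_0)$. Since $|x_i(r_0)-\tilde p|\le\sigma h\le Cm\varepsilon h$,

$$x_i(r_0+t)-\tilde p=t\bigl(e+O(m\varepsilon)\bigr)\qquad(h\le t\le t_1).$$

We can therefore reparametrize these pieces of strands by their distance from $\tilde p$. They form an $(m,Cm\varepsilon)$-bundle with centre $\tilde p$ over $[2h,t_1/2]$. We mark its data with tildes.

For $4h\le t\le t_1/4$, put $\tilde r=|x_1(r)-\tilde p|$. On the segment from $x_1(r)$ to $x_i(r)$, the function $|x-\tilde p|-|x-p|$ has gradient $O(m\varepsilon)$. So the distance of $x_i(r)$ from $\tilde p$ is $\tilde r+O(m\varepsilon|X(r)|)$, and

$$|\tilde x_i(\tilde r)-x_i(r)|\le Cm\varepsilon|X(r)|.$$

Consequently $\tilde X(\tilde r)\neq0$ and

$$|\tilde\xi(\tilde r)-\xi(r)|\le Cm^2\varepsilon\le\tfrac14m^{-2}. \tag{3.4}$$

Apply Lemma 3.2 to the new bundle. The complement of $\tilde I_0$ is covered by $Cm^2$ intervals on which $\tilde\xi$ has oscillation at most $m^{-2}/2$. By (3.4), the corresponding intervals in $r$ are split. The values of $t$ corresponding to $\tilde I_0$ have bounded ratio, so $\xi$ has bounded length there by (3.3).

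This covers the side $r>r_0$. For the other side, reverse the strands and use the function $|x-\tilde p|+|x-p|$. The claim follows.

*Step 3: induction.* For fixed $\varepsilon$, let $K(m)$ be the supremum of the vertex counts of bundles with at most $m$ strands. Counting also the vertices over the endpoints of the intervals, we get

$$K(1)=0,\qquad K(m)\le1+Cm^2\bigl(2K(m-1)+2m\bigr).$$

This proves the proposition. ∎

## 4. Proof of Theorem A

Let $V$ be as in Proposition 2.1. Put $\delta=c_0\Lambda^{-8}$, with $c_0$ small, and assume $\kappa\le\delta/\Lambda$. For a centre $p\in V\cap B_1$, define $\Phi_p(r)=F(r)+\delta r$. By (2.3) and (2.4),

$$\Phi_p'\ge\frac G{2r}\ge\frac{n-F}r\ge0. \tag{4.1}$$

Below, $q$ denotes an integer.

**Lemma 4.1.** *If $\Phi_p(r)\le q+1-3\delta$, then $\Phi_p(\delta r)\le q+3\delta$.*

*Proof.* Otherwise $F>q$ on $[\delta r,r]$, so $n\ge q+1$ there. By (4.1), the function $t(q+1-\Phi_p(t))$ is nonincreasing on this interval. Comparing its endpoint values gives $3\delta r\le\delta r$, a contradiction. ∎

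**Lemma 4.2.** *Suppose $|\Phi_p-q|\le3\delta$ on $[a,b]\subset(0,2]$. Then $V$ has at most $K=\Lambda^{C\Lambda}$ vertices in the shell $2a<|x-p|<b/2$.*

*Proof.* We show that $V$ is a bundle in this shell. On $[a,b]$ we have $|F-q|\le5\delta$, so $1\le q\le2\Lambda$ and $n\ge q$. Moreover $\int_a^bG\,dr/r\le12\delta$. At each regular radius one of the following holds:

- $n=q$, and $\sum|\tau_i-\omega_i|^2=2(n-F)\le10\delta$.
- $n>q$, and $G\ge1$.

Suppose the second case occurs in $[2a,b/2]$. Let $(r_1,r_2)\subset(a,b)$ be the maximal interval around that radius on which $n>q$ at all regular radii. Then $\log(r_2/r_1)\le12\delta$, so $a<r_1<r_2<b$. Also $n=q$ just below $r_1$ and just above $r_2$, while $F+G\le(\Lambda+1)G$ between them.

Move $r_1$ slightly down and $r_2$ slightly up, to regular radii with $n=q$. We can do this so that the length $\ell$ of $V$ between the two spheres satisfies

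$$\ell\le2\Lambda J,\qquad\text{where}\quad 0<J:=\int_{r_1}^{r_2}G\,dr\le24\delta r_1.$$

Note that $J$ is the integral of $1-(\tau\cdot\omega)^2$ over this part of $V$.

Let $D$ be a component of this part, of length $\ell_D$. Choose $y\in D$, put $e=\omega(y)$, and let $\pi$ be the orthogonal projection onto $e^\perp$. On $D$,

$$|x-y|\le\ell_D,\qquad|\omega-e|\le2\ell/r_1\le\sqrt\delta.$$

The component has at most $2q$ ends, counted with multiplicity, and $|\pi\tau|\le5\sqrt\delta$ at each. Taking $v=\pi(x-y)$ in (2.2) gives

$$\int_D|\pi\tau|^2\le10q\sqrt\delta\,\ell_D+\kappa\ell_D^2\le C\Lambda\sqrt\delta\,\ell_D.$$

Now $1-(\tau\cdot\omega)^2\le2|\pi\tau|^2+2|\omega-e|^2$. Summing over components yields

$$J\le C\Lambda\sqrt\delta\,\ell\le C\Lambda^2\sqrt\delta\,J,$$

which is impossible for small $c_0$.

Thus $n=q$ at every regular radius of the shell, and all tangents are within $\varepsilon=\sqrt{10\delta}$ of the radial direction. At a vertex, the sums of the $c_i$ over incoming and outgoing edges agree. Each sum is within $5\delta$ of the corresponding total multiplicity, so these multiplicities agree too.

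Matching incoming with outgoing edges produces a $(q,\varepsilon)$-bundle. For small $c_0$ we have $\varepsilon\le c_1q^{-4}$, and Proposition 3.1 applies. ∎

*Proof of Proposition 2.1.* Say that a set $S$ of vertices in $B_1$ has *level $q$* if, for some $r\in(0,2]$,

$$\operatorname{diam}S\le r,\qquad\Phi_p(r)\le q-3\delta\quad\text{for all }p\in S.$$

Let $v_q$ be the largest size of such a set. By (2.4), $v_1=0$, and the set of all vertices in $B_1$ has level $\lceil\Lambda\rceil+1$.

Let $S$ have level $q+1$, with radius $r$. Divide it into at most $C\Lambda/\delta$ sets $S'$ of diameter less than $\delta r/2$. For $p\in S'$ put

$$a(p)=\sup\{t\le\delta r:\Phi_p(t)\le q-3\delta\},\qquad\sup\emptyset=0.$$

Choose $p\in S'$ for which $a=a(p)$ is smallest.

By Lemma 4.1, $|\Phi_p-q|\le3\delta$ on $(a,\delta r]$. By Lemma 4.2, at most $K$ points of $S'$ lie farther than $2a$ from $p$. When $a=0$, we let the inner radius in that lemma tend to zero, and only $p$ remains.

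When $a>0$, the remaining points split into at most $C\Lambda$ sets of diameter at most $a$. Each has level $q$, by minimality of $a$ and (4.1). Hence

$$v_{q+1}\le C\Lambda\delta^{-1}\,(K+1+C\Lambda v_q).$$

Iterating $\lceil\Lambda\rceil$ times gives the bound $\Lambda^{C\Lambda}$. ∎

*Proof of Theorem A.* (1) Shrink $U'$ to be relatively compact. Dilate by a fixed factor so that $\kappa\le1/10$ and $M\cap\overline B_4(p)$ is a compact subset of $U'$ for all $p\in U$. This changes $L$ by a fixed factor.

Put $\Lambda=8L$ and $R=c\Lambda^{-9}$. By (2.4), $V\cap U$ is covered by at most $2L/R$ balls $B_R(p)$ with $p\in V\cap U$, and $V\cap B_{4R}(p)$ has length at most $\Lambda R$. Dilate each ball by $1/R$ and apply Proposition 2.1.

(2) We may assume $N\ge2$. A vector of norm $\beta$ is a sum of at most $\beta+2$ unit vectors. So we can balance the graph by attaching at most $2k+b$ rays. After subdividing at intersections and adding multiplicities on overlaps, we get a net whose vertices include the original balanced vertices.

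Shrink this net until the original graph lies in $B_1$ and the total length in $B_4$ is at most $5(2k+b)$. Apply Proposition 2.1 with $\kappa=0$. ∎

In a closed manifold, (2.4) also bounds the degrees, the multiplicities and the number of components of a net in terms of its length. We obtain:

**Bounded complexity.** *In a fixed closed Riemannian manifold, the nets of length at most $L$ can be cut into boundedly many short geodesic segments, with bounded multiplicities.*

*Proof of Corollary C.* By bounded complexity, each net of length at most $L$ gives a critical point of one of finitely many functions

$$\sum_{e=uv}m_e\,d(z_u,z_v),\quad\text{defined on }\{z:\ 0<d(z_u,z_v)<\operatorname{inj}(M)/2\text{ for all }e\}.$$

For an analytic metric these functions are globally subanalytic. Their sets of critical values are globally subanalytic and null, hence finite.

For unit spheres, $A(x,\tau)=-x$, so all our constants are independent of the dimension. A net of length at most $L$ therefore lies in a great sphere whose dimension is bounded in terms of $L$. So only finitely many lengths below $L$ occur in all unit spheres together. Finally, a tangent cone of a two-dimensional stationary integral varifold is the cone over a spherical net, and its density is the length of that net divided by $2\pi$. ∎

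## 5. A Sard lemma for degenerating critical points

The next lemma is in the spirit of the Sard theorem for asymptotic critical values [KOS], but it allows arbitrary smooth coefficients.

We use semialgebraic choice and the decomposition of a semialgebraic set into finitely many smooth semialgebraic manifolds [BCR]. We also use Puiseux's theorem with a parameter [P]: if $w(\lambda,t)$ is bounded and semialgebraic on $(0,1)^2$, then for some integer $k\ge1$ the map $w(\lambda,t^k)$ extends analytically across $t=0$ over some open interval of values of $\lambda$.

**Lemma 5.1.** *Let $\mathcal Z\subset\mathbb R^d$ be a smooth semialgebraic submanifold. Let $\psi:\mathcal Z\to\mathbb R$ and $\varphi:\mathcal Z\to\mathbb R^m$ be smooth and semialgebraic. Let $\mathbf a:O\to\mathbb R^m$ be any smooth map on an open set $O\subset\mathbb R\times\mathbb R^d$. Put*

$$\mathcal L_s(z)=\psi(z)+\mathbf a(s,z)\cdot\varphi(z).$$

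*Let $\Sigma$ be the set of $s$ for which $\mathcal L_s$ has critical points $z_j\in\mathcal Z$ such that*

$$z_j\to z_\infty,\quad(s,z_\infty)\in O,\quad\psi(z_j)\to0,\quad0\ne\varphi(z_j)\to0,\quad\liminf_j\frac{\partial_s\mathcal L_s(z_j)}{|\varphi(z_j)|}>0.$$

*Then $\Sigma$ is meagre.*

The limit $z_\infty$ need not belong to $\mathcal Z$.

*Proof.* Let $W$ be the set of tuples $(z,u,a,b,\nu,H)$ with $z\in\mathcal Z$, $a\in\mathbb R^m$ and $b\in\mathbb R^d$, such that

$$\nu=|\varphi(z)|>0,\qquad u=\varphi(z)/\nu,\qquad H=\psi(z)+a\cdot\varphi(z),$$

$$d\psi+a\cdot d\varphi+\nu\,b\cdot dz=0\quad\text{on }T_z\mathcal Z.$$

This set is semialgebraic and does not involve $\mathbf a$. Along every smooth curve in $W$,

$$dH=\nu\,\Omega,\qquad\text{where }\ \Omega=u\cdot da-b\cdot dz. \tag{5.1}$$

Decompose $\{(z,u,a,b):(z,u,a,b,0,0)\in\overline W\}$ into finitely many smooth semialgebraic manifolds $W_i$.

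We claim that $\Omega$ vanishes on each $W_i$. Otherwise there is a bounded smooth semialgebraic arc $\gamma(\lambda)$ in $W_i$ with $\Omega(\gamma')\neq0$ everywhere. Choose semialgebraically $w(\lambda,t)\in W$ within distance $t$ of $(\gamma(\lambda),0,0)$.

After restricting $\lambda$ and substituting a power of $t$, the map $w$ is analytic across $t=0$. Restricting $\lambda$ again, write $\nu=t^l\nu_0$ with $\nu_0(\lambda,0)\ne0$. By (5.1), $\partial_tH$ is divisible by $t^l$. Since $H(\lambda,0)=0$, the function $H$ is divisible by $t^{l+1}$. So is $\partial_\lambda H=\nu\,\Omega(\partial_\lambda w)$. Hence $\Omega(\gamma')=0$, a contradiction. This proves the claim.

Now let $s\in\Sigma$. The critical points $z_j$ give points of $W$ with

$$a_j=\mathbf a(s,z_j),\qquad b_j=u_j\cdot\nabla_z\mathbf a(s,z_j).$$

A subsequence of $(z_j,u_j,a_j,b_j)$ converges to a point $(z,u,a,b)$ of some $W_i$, at which

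$$a=\mathbf a(s,z),\qquad b=u\cdot\nabla_z\mathbf a(s,z),\qquad u\cdot\partial_s\mathbf a(s,z)>0. \tag{5.2}$$

On the open subset of $\mathbb R\times W_i$ where $(s,z)\in O$ and $u\cdot\partial_s\mathbf a>0$, consider the function $\Theta=u\cdot(a-\mathbf a(s,z))$. Since $\partial_s\Theta<0$, its zero set $Y_i$ is a smooth manifold. A point satisfying (5.2) lies on $Y_i$, and there

$$d\Theta=\Omega-(u\cdot\partial_s\mathbf a)\,ds=-(u\cdot\partial_s\mathbf a)\,ds.$$

Thus $s$ is a critical value of the projection $Y_i\to\mathbb R$. The critical values form a σ-compact set, which is null by Sard's theorem and hence meagre. ∎

## 6. Proof of Theorem B

Now $M$ is closed, balls are intrinsic, and the space of metrics has the $C^\infty$ topology. Convergence of nets means weak convergence of their length measures, and we fix a metric $\mathbf d$ for this convergence. By (2.4), convergence of nets implies Hausdorff convergence of their supports.

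### 6.1. Staffa's theorem

We use the structure theorem and the bumpy metrics theorem of [S]; see also [LS, §2].

*Let $\Gamma$ be a connected weighted graph that is a circle or has all degrees at least three. The pairs consisting of a $C^3$ metric and an embedded stationary net $\Gamma\to M$, modulo reparametrization, form a second countable $C^1$ Banach manifold. The projection to the space of metrics is Fredholm of index zero, and its differential is invertible exactly at the nondegenerate nets. For a residual set of smooth metrics, called bumpy, all connected nets are nondegenerate.*

By the inverse function theorem and second countability, the nondegenerate connected nets of all smooth metrics lie on countably many *branches*. A branch assigns to each $g$ in an open set $\mathcal U$ a nondegenerate $g$-net $V(g)=f_g(\Gamma)$. The embedding $f_g$ has constant speed on edges and depends continuously on $g$. For a circle, we fix the base point by a small transversal hypersurface.

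We take the branches small enough to have local uniqueness: if $g,g'\in\mathcal U$ and $V(g)$ is also a $g'$-net with the same arclength, then $f_{g'}=f_g$.

### 6.2. A deformation that fixes a net

Let $V$ be a connected $g$-net. A *ball system* for $(g,V)$ consists of a number $\rho>0$ and a nonempty finite set $P\subset V$ containing all vertices, such that:

- Each component of $V\setminus P$ is shorter than the injectivity radius.
- The balls $\overline B(p,3\rho)$, $p\in P$, are disjoint, and each meets $V$ only in radial segments from its centre.

In particular, $6\rho$ is less than the injectivity radius.

Fix a smooth $\chi\ge0$ on $[0,\infty)$ that equals $1$ on $[0,2]$ and has support in $[0,3)$. On each ball, with $r=d_g(p,\cdot)$, put

$$g_s=dr^2+e^{s r^2\chi(r/\rho)}(g-dr^2). \tag{6.1}$$

Elsewhere put $g_s=g$. These metrics are smooth, because $r^2(g-dr^2)$ is smooth. They have the same radial geodesics and the same normal coordinates on the balls. Hence $V$ is a $g_s$-net with unchanged arclength.

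An *approximating sequence* is a sequence of connected nets $V_j\ne V$, converging to $V$, whose vertices all lie in $\bigcup_pB(p,\rho/2)$.

**Proposition 6.1.** *Suppose $(P,\rho)$ is a ball system for $(g_s,V)$ for all $s$ in an open interval. The set of $s$ in this interval for which there is an approximating sequence of $g_s$-nets is meagre.*

*Proof. Step 1: a configuration space.* Consider such a sequence. Outside the balls $B(p,\rho/2)$, the $V_j$ consist of unbroken geodesics in shrinking neighbourhoods of $V$. These converge smoothly to arcs of $V$. For large $j$, cutting along the spheres $\partial B(p,\rho)$ therefore divides $V_j$ into pieces of two kinds:

- *Inner edges*, each lying in one ball $\overline B(p,\rho)$.
- *Bridges*, each close to an arc of $V\setminus\bigcup_pB(p,\rho)$.

The bridges near an arc have the same total multiplicity as that arc. Subdivide the inner edges so that they are shorter than the injectivity radius. By bounded complexity, a subsequence has fixed combinatorial data: the weighted graph, and the assignment of its pieces to balls and arcs. There are countably many choices of data, so it suffices to treat one.

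Use normal coordinates on each ball. Let each cut node vary in the open hemisphere of $\{|x|=\rho\}$ centred at its limiting position. Let the other nodes vary in $\{|x|<\rho\}$. Require the endpoints $x_e,y_e$ of each inner edge $e$ to be distinct, and put

$$\ell_e=|y_e-x_e|,\qquad\tau_e=(y_e-x_e)/\ell_e,\qquad w_e=x_e-(x_e\cdot\tau_e)\tau_e.$$

Let $z$ record all node positions and all $\ell_e$ and $\tau_e$. These points form a bounded smooth semialgebraic manifold $\mathcal Z$, independent of $s$. For a bridge $e$, let $\zeta_e$ consist of the orthogonal projections of its two endpoints to the equatorial planes of their hemispheres.

The net $V_j$ gives a point $z_j\in\mathcal Z$. After passing to a subsequence, $z_j$ converges in the ambient Euclidean space.

*Step 2: the length function.* Write $d_s$ for the distance of $g_s$. For $|\tau|=1$ and $|x|,|x+\ell\tau|<2\rho$, we can write $\exp_x^{-1}(x+\ell\tau)=\ell v$, where $v$ is smooth in $(s,x,\tau,\ell)$ and nonzero, including at $\ell=0$. Hence, for $\ell\ge0$,

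$$d_s(x,x+\ell\tau)=\ell\,D(s,x,\tau,\ell)$$

with $D$ smooth.

If $x\in\mathbb R\tau$, the segment is radial, so $D=1$. At such points the derivatives of $D$ in $x$ perpendicular to $\tau$ vanish, by the first variation formula and Gauss's lemma. Taylor's formula in $w_e$ therefore gives

$$d_s(x_e,y_e)=\ell_e+\ell_e\,B_e(s,z)(w_e,w_e),$$

where the bilinear form $B_e$ is smooth, including at $\ell_e=0$. We extend it to nonunit $\tau_e$ by normalizing $\tau_e$.

The limiting arc of a bridge has length $\ell_e^0$, independent of $s$, and is orthogonal to both spheres. So the distance between the endpoints of the bridge is

$$\ell_e^0+B_e(s,z)(\zeta_e,\zeta_e),$$

with $B_e$ smooth near $\zeta_e=0$.

Let $m_e$ be the multiplicities. The total length minus the length of $V$ is thus exactly of the form $\mathcal L_s=\psi+\mathbf a(s,\cdot)\cdot\varphi$ of Lemma 5.1, with

$$\psi=\sum_{\rm inner}m_e\ell_e+\sum_{\rm bridges}m_e\ell_e^0-\operatorname{length}(V),$$

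$$\varphi=\bigl((m_e\ell_e\,w_e\otimes w_e)_{\rm inner},\ (m_e\,\zeta_e\otimes\zeta_e)_{\rm bridges}\bigr).$$

By stationarity, $z_j$ is a critical point of $\mathcal L_s$.

We have $\zeta_e\to0$. Each inner edge either shrinks to a point or converges to a geodesic segment of $V$, which lies on a line through the origin. Thus $\varphi(z_j)\to0$. Since the lengths converge, $\psi(z_j)\to0$ too.

Suppose $\varphi(z_j)=0$. Then the bridges coincide with the arcs of $V$, and all inner edges lie on lines through the origin. Balancing forces the multiplicity to be constant on each open ray. Hence $V_j=V$, which is excluded. So $\varphi(z_j)\ne0$.

*Step 3: positivity.* Constants in this step are independent of $j$. For a minimizing geodesic $\gamma$ shorter than the injectivity radius, (6.1) gives

$$\partial_sd_s=\frac12\int_\gamma\chi(r/\rho)\,r^2\sin^2\theta. \tag{6.2}$$

Here $\theta$ is the angle with the radial direction, and the integral is over the parts of $\gamma$ in the balls.

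Suppose a unit speed geodesic has velocity $v$ at a point $x$ with $|x|\le2\rho$, and $r\sin\theta\le\eta$ there. Then $x$ is within $C\eta$ of the line $\mathbb Rv$, which is a geodesic. For small $\eta$, smooth dependence on initial data shows that the given geodesic stays $C\eta$-close to this line in $C^1$ while it remains in $\overline B(p,2\rho)$.

Apply this to an inner edge, taking $\eta$ to be the minimum of $r\sin\theta$ on it. We get $|w_e|\le C\eta$, an inequality that is trivial when $\eta$ is not small. By (6.2),

$$\partial_sd_s\ge c\,\ell_e|w_e|^2.$$

A bridge between the balls around $p$ and $p'$ has length at least $\rho/2$ in each of $\overline B(p,2\rho)$ and $\overline B(p',2\rho)$. Put $\eta^2=\partial_sd_s$, which tends to zero. By (6.2), each of these two portions contains a point with $r\sin\theta\le C\eta$. So the extended bridge passes within $C\eta$ of both $p$ and $p'$.

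The arc from $p$ to $p'$ is shorter than the injectivity radius, so nearby geodesics depend smoothly on their endpoints. Hence $|\zeta_e|\le C\eta$, that is,

$$\partial_sd_s\ge c|\zeta_e|^2.$$

Summing gives $\partial_s\mathcal L_s(z_j)\ge c|\varphi(z_j)|$. Lemma 5.1 completes the proof. ∎

### 6.3. Generic finiteness

Fix a branch, a rational $\rho>0$, and a finite set $P_0\subset\Gamma$ consisting of the vertices and some points with rational parameter. Let $\mathcal U'\subset\mathcal U$ be the set of metrics $g$ for which $(f_g(P_0),\rho)$ is a ball system. This set is open, since the injectivity radius is lower semicontinuous in the metric.

For $g\in\mathcal U'$ define $\Psi_s(g)=g_s$ by (6.1). This is continuous in $(s,g)$. If $\Psi_s(g)\in\mathcal U'$, local uniqueness gives $f_{\Psi_s(g)}=f_g$, and hence $\Psi_{-s}\Psi_s(g)=g$. Thus $\Psi_s$ is a homeomorphism between the open sets $\mathcal U'\cap\Psi_s^{-1}\mathcal U'$ and $\mathcal U'\cap\Psi_{-s}^{-1}\mathcal U'$.

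Let $\mathcal O_j$ be the set of $g\in\mathcal U'$ that have a nondegenerate connected net $V'$ with

$$0<\mathbf d(V',V(g))<1/j$$

and with all vertices in the open balls $B(p,\rho/2)$, $p\in f_g(P_0)$. Since $V'$ lies on a branch, $\mathcal O_j$ is open.

We claim that $\mathcal B=\bigcap_j\mathcal O_j$ is nowhere dense. Suppose it is dense in a nonempty open set $\mathcal W\subset\mathcal U'$. Choose a nonempty open set $\mathcal W_1$ and $s_0>0$ with $\Psi_s(\mathcal W_1)\subset\mathcal W$ for $|s|<s_0$. For each $j$ and each rational interval $J\subset(-s_0,s_0)$, the set

$$\{g\in\mathcal W_1:\Psi_s(g)\in\mathcal O_j\text{ for some }s\in J\}$$

is open and dense in $\mathcal W_1$. By Baire's theorem, some $g$ lies in all these sets. For this $g$, each set $\{s:\Psi_s(g)\in\mathcal O_j\}$ is open and dense in $(-s_0,s_0)$. Approximating sequences then exist for a residual set of $s$, contradicting Proposition 6.1. This proves the claim.

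There are countably many sets $\mathcal B$. Let $g$ be bumpy and lie in none of them. Such metrics form a residual set.

Suppose $g$ has infinitely many distinct connected nets $V_j$ of bounded length. By bounded complexity, after passing to a subsequence their segments converge, some possibly to points. Stationarity passes to the limit, and by (2.4) the limit is nonzero and connected. It is therefore a connected net $V$, which lies on a branch. The vertices of $V_j$ accumulate only at a finite set $Q\subset V$.

Choose a ball system with rational $\rho$ whose centres include $Q$. Then move the centres that are not vertices slightly, to points with rational parameter. For large $j$, all vertices of $V_j$ lie in the balls of radius $\rho/2$. So $g$ belongs to the corresponding $\mathcal B$, a contradiction.

Every net is a disjoint union of connected nets. Hence $g$ has finitely many nets below every length.

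### 6.4. An open dense set

Let $\mathcal N(g)$ be the number of nondegenerate connected nets of length less than $L$. It is lower semicontinuous, because these nets lie on branches. By §6.3 it is finite on a residual set.

Apply Baire's theorem to the closed sets $\{\mathcal N\le k\}$. Every nonempty open set then contains a nonempty open subset on which $\mathcal N$ is bounded. The maximum of $\mathcal N$ on that subset is attained on an open set. So $\mathcal N$ is finite and locally constant on an open dense set.

Suppose a metric $g$ in this set has a degenerate connected net $V$ of length less than $L$. We use a conformal perturbation, as in [IMN]. Let $h$ be $d(\cdot,V)^2$ times a sum of small nonnegative bump functions, one positive at an interior point of each edge. For $e^{2sh}g$, the net $V$ is stationary and has the same length. Its second variation is $\mathcal Q+s\mathcal H$, where $\mathcal Q$ is the second variation for $g$ and

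$$\mathcal H(J,J')=\int_V\operatorname{Hess}h(J,J').$$

We show that $V$ is nondegenerate for small $s\ne0$. Otherwise take nonzero $s_j\to0$ and null vectors $J_j$ whose normal parts have supremum norm one. The normal parts solve linear Jacobi equations with convergent coefficients, so a subsequence of them converges. They also determine the values of $J_j$ at the vertices. After subtracting tangential fields, $J_j$ therefore converges to a null vector $J$ of $\mathcal Q$ with nonzero normal part. But

$$0=(\mathcal Q+s_j\mathcal H)(J_j,J)=s_j\mathcal H(J_j,J),$$

so $\mathcal H(J,J)=0$. The normal part of $J$ then vanishes on a subarc of every edge, and hence everywhere. This is a contradiction.

The $\mathcal N(g)$ nondegenerate nets persist and remain distinct from $V$. Thus $\mathcal N(e^{2sh}g)>\mathcal N(g)$ for small $s\ne0$, contradicting local constancy. So every connected $g$-net of length less than $L$ is nondegenerate, and there are exactly $\mathcal N(g)$ of them. This proves Theorem B. ∎

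## References

- [AA] W. Allard and F. Almgren, *The structure of stationary one dimensional varifolds with positive density*, Invent. Math. 34 (1976).
- [B] H. Bosch, *A partial ε-regularity theorem for integral stationary geodesic networks in $\mathbb R^n$*, arXiv:2607.23872.
- [BCR] J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [CM] O. Chodosh and C. Mantoulidis, *The p-widths of a surface*, arXiv:2107.11684.
- [FGKN] Frolov et al., preprint on geodesic nets in the Euclidean plane and on surfaces (2026), quoted here from [B].
- [I] R. Illner, *On the number of collisions in a hard sphere particle system in all space*, Transport Theory Statist. Phys. 18 (1989).
- [IMN] K. Irie, F. Marques and A. Neves, *Density of minimal hypersurfaces for generic metrics*, Ann. of Math. 187 (2018).
- [KOS] K. Kurdyka, P. Orro and S. Simon, *Semialgebraic Sard theorem for generalized critical values*, J. Differential Geom. 56 (2000).
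- [LS] Y. Liokumovich and B. Staffa, *Generic density of geodesic nets*, arXiv:2107.12340.
- [NP] A. Nabutovsky and F. Parsch, *Geodesic nets: some examples and open problems*, arXiv:1904.00483.
- [P] W. Pawłucki, *Le théorème de Puiseux pour une application sous-analytique*, Bull. Polish Acad. Sci. Math. 32 (1984).
- [S] B. Staffa, *Bumpy metrics theorem for geodesic nets*, arXiv:2107.12446.
- [Si] Ya. Sinai, *Billiard trajectories in a polyhedral angle*, Russian Math. Surveys 33 (1978).
- [W] B. White, *The space of minimal submanifolds for varying Riemannian metrics*, Indiana Univ. Math. J. 40 (1991).
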